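\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{result}{Result}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{claim}[lemma]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\sd}{\mathbin{\triangle}}

\title{Sharp Palette Sparsification for $(\deg+1)$ List-Coloring}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Give each vertex $v$ of an $n$-vertex graph an arbitrary list of more than $\deg(v)$ colors, and let it keep $\ell$ of them, chosen at random. We determine how large $\ell$ must be for a proper coloring to survive.
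\begin{itemize}
\item For lists of size $\deg(v)+1$, a coloring survives with probability at least $\exp(-ne^{-\ell})-o(1)$, and the complete graph attains this bound. Thus $\ell=\ln n+\omega(1)$ is sufficient and necessary. The best previous bound was $O(\log^2 n)$, due to Halld\'orsson, Kuhn, Nolin, and Tonoyan. The result proves, in a stronger form, a conjecture of Kahn and Kenney, and it improves the known bound even for $(\Delta+1)$ coloring.
\item For lists of size $(1+\eps)\deg(v)$, taking $\ell=O_\eps(\sqrt{\log n})$ suffices. This improves the $O_\eps(\log n)$ bound of Alon and Assadi and is optimal up to the constant.
\end{itemize}
\end{abstract}

\section{Introduction}

Let $G$ be a graph with $n$ vertices and maximum degree $\Delta$, in which every vertex $v$ has a list $S(v)$ of colors. If $|S(v)|\ge\deg(v)+1$ for all $v$, the greedy algorithm colors $G$ properly from these lists. A \textbf{palette sparsification theorem} says that very little of each list is needed. Every vertex independently samples a uniformly random set $L(v)\subseteq S(v)$ of $\ell$ colors, and with high probability $G$ is still \emph{$L$-colorable}, that is, it has a proper coloring in which each $v$ gets a color from $L(v)$. Edges whose endpoints have disjoint samples can then be ignored, which makes these theorems useful for sublinear algorithms.

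The first such theorem, by Assadi, Chen, and Khanna~\cite{ACK}, gives $\ell=O(\log n)$ for $S(v)=\{1,\dots,\Delta+1\}$. Alon and Assadi~\cite[Theorem 3]{AA} introduced the local setting, where list sizes follow the degrees. They obtained $\ell=O(\log n)$ for $S(v)=\{1,\dots,\deg(v)+1\}$, and $\ell=O(\eps^{-1}\log n)$ for arbitrary lists of size $(1+\eps)\deg(v)$. Halld\'orsson, Kuhn, Nolin, and Tonoyan~\cite{HKNT} handled arbitrary lists of size $\deg(v)+1$, with $\ell=O(\log^2n)$.

In another direction, Kahn and Kenney proved that $\ell=(1+o(1))\ln n$ suffices for $\{1,\dots,\Delta+1\}$~\cite{KK1}, and then for arbitrary lists of size $\Delta+1$~\cite{KK2}. They conjectured the same for lists of size $\deg(v)+1$~\cite[Conjecture 1.4]{KK2}. They also suggested, without proof, that $\ln n+\omega(1)$ should suffice in their theorem. For lists of size $\deg(v)+1$, even the bound $O(\log n)$ is stated as a conjecture by Ashvinkumar and Kenney~\cite{AK}. All of these are special cases of one question:
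\begin{quote}
\emph{Is any instance that the greedy algorithm is guaranteed to color harder to sparsify than a complete graph?}
\end{quote}

\subsection{Our Contributions}

We show that asymptotically the answer is no. Table~\ref{tab} compares our bounds with earlier ones.

\begin{table}[t]
\centering
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|l||l|l|}
\hline
\textbf{List $S(v)$} & \textbf{Previous bound on $\ell$} & \textbf{This paper}\\ \hline\hline
$\{1,\dots,\Delta+1\}$ & $(1+o(1))\ln n$ \cite{KK1} & $\ln n+\omega(1)$\\
any $\Delta+1$ colors & $(1+o(1))\ln n$ \cite{KK2} & $\ln n+\omega(1)$\\
$\{1,\dots,\deg(v)+1\}$ & $O(\log n)$ \cite{AA} & $\ln n+\omega(1)$\\
any $\deg(v)+1$ colors & $O(\log^2 n)$ \cite{HKNT} & $\ln n+\omega(1)$\\
any $(1+\eps)\deg(v)$ colors & $O_\eps(\log n)$ \cite{AA} & $O_\eps(\sqrt{\log n})$\\ \hline
\end{tabular}
\caption{Sample sizes that give a proper coloring with probability $1-o(1)$.}\label{tab}
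\end{table}

\paragraph{$(\deg+1)$ List-Coloring.} Our main result finds the worst-case success probability.

\begin{result}[Informal -- see Theorem~\ref{thm:main}]
Over all $n$-vertex graphs and all lists of size $\deg(v)+1$, the minimum probability of being $L$-colorable is $\exp(-ne^{-\ell})+o(1)$.
\end{result}

As in~\cite{ACK,AA,HKNT,KK1,KK2}, we split the graph into sparse vertices and almost-cliques, an approach that goes back to~\cite{Reed,HSS}. We also use random partial colorings to give vertices spare colors, following~\cite{MR,EPS}. The list version of this technique, including the separate treatment of colors that many neighbors compete for, is due to~\cite{HKNT}. Three further ideas lead to the exact bound.

First, we color an almost-clique by an augmenting path search that looks at one sampled color at a time. With $k$ of its $m$ vertices uncolored, each look succeeds with probability about $k/m$, and the search gets stuck only after looking at nearly all samples. It therefore behaves like a coupon collector. Augmenting paths were used for palette sparsification in~\cite{FGHKN}, and harmonic sums of this kind appear in the analysis of random recoloring~\cite{CS}.

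Second, a sparse vertex may never gain spare colors~\cite{HKNT}, so we track a different quantity, the average competition for the colors in its list. We show that a random partial coloring pushes this quantity below $1$.

Third, when degrees are comparable to $\log n$, a random partial coloring fails at a vertex too often for a union bound. Kahn and Kenney~\cite{KK2} meet this difficulty with the local lemma. We use the Moser--Tardos algorithm~\cite{MT}, which here repairs all failures with only $O(\sqrt{\log n})$ samples per vertex.

\paragraph{$(1+\eps)\deg$ List-Coloring.} Slightly longer lists allow much smaller samples.

\begin{result}[Informal -- see Theorem~\ref{thm:eps}]
For arbitrary lists of size $(1+\eps)\deg(v)$, sampling $O_\eps(\sqrt{\log n})$ colors per vertex suffices.
\end{result}

Alon and Assadi~\cite[Theorem 1]{AA} proved this for the common palette $\{1,\dots,(1+\eps)\Delta\}$, using a theorem of Reed and Sudakov~\cite{RS}. We follow their outline with the average-degree version of that theorem~\cite{GS,KaKe}. The new difficulty is that a vertex's own sample can be unrepresentative of its list, and we color such vertices first.

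\subsection{Implication to Streaming Algorithms}

Our theorems give single-pass algorithms that store $O(n\log^2 n)$ edges for $(\deg+1)$ list-coloring and $O_\eps(n\log n)$ edges for $(1+\eps)\deg$ list-coloring (Section~\ref{sec:stream}). The same reduction applied to the earlier theorems gives $O(n\log^4n)$ and $O_\eps(n\log^2n)$ edges. We do not consider running times.

\section{Preliminaries}

\paragraph{Notation.} We write $N(v)$ and $N[v]$ for open and closed neighborhoods, and ``w.h.p.'' for ``with probability $1-o(1)$''. An \textbf{instance} is a graph with lists $S(v)$ of size $s(v):=|S(v)|\ge\deg(v)+1$. The \textbf{slack} of $v$ is $s(v)-\deg(v)-1$. A \emph{sub-instance} is an induced subgraph with the same lists. A proper partial coloring leaves a \emph{residual instance}, in which colored vertices are deleted and their colors are removed from their neighbors' lists. Neither operation decreases slack.

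For a vertex $v$, any color $c$, and a vertex set $X$, put
\[
N(v,c):=\{u\in N(v): c\in S(u)\},\qquad w(X):=\sum_{x\in X}\frac1{s(x)},\qquad \mu(v,c):=w(N(v,c)).
\]
Summing over all colors gives $\sum_c\mu(v,c)=\deg(v)<s(v)$. For $B\in[1,\infty]$, the \textbf{load} of $v$ is
\begin{equation}\label{eq:load}
\lambda_B(v):=\frac1{s(v)}\sum_{c\in S(v)}\min\{B,\mu(v,c)\}\ \le\ \frac1{s(v)}\sum_{u\in N(v)}\frac{|S(u)\cap S(v)|}{s(u)} .
\end{equation}
If some vertices are deleted and each remaining list loses at most a $\theta$ fraction of its colors, then loads grow by a factor of at most $(1-\theta)^{-2}$.

\subsection{Probabilistic Tools}

\begin{proposition}[Chernoff bounds; see~\cite{DR}]\label{prop:chernoff}
Let $X$ be a sum of independent, or negatively associated, random variables in $[0,b]$, with $\mu_-\le\E X\le\mu_+$. For $\theta\in(0,1]$ and $t\ge\mu_+$,
\begin{gather*}
\Pr(X\le(1-\theta)\mu_-)\le e^{-\theta^2\mu_-/2b},\qquad \Pr(X\ge(1+\theta)\mu_+)\le e^{-\theta^2\mu_+/3b},\\
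\Pr(X\ge t)\le(e\mu_+/t)^{t/b}.
\end{gather*}
Moreover, suppose that vertices independently pick at most one color each, and that $X_c$ is an increasing function of the set of vertices picking $c$. Then the variables $X_c$ are negatively associated.
\end{proposition}

\begin{proposition}[McDiarmid~\cite{McD}]\label{prop:mcd}
If $X$ is a function of $k$ independent variables and changing one of them changes $X$ by at most $b$, then $\Pr(X\le\E X-t)\le e^{-2t^2/kb^2}$ for all $t>0$.
\end{proposition}

Given bad events determined by independent variables, the Moser--Tardos algorithm samples all the variables and then, as long as some bad event holds, resamples the variables of one such event.

\begin{proposition}[\cite{MT}]\label{prop:mt}
Suppose there are $N$ bad events, each of probability at most $q$ and each sharing variables with at most $d$ events, itself included. If $eqd\le1/2$, then with probability at least $1-2N(eqd)^T$ the algorithm stops before any variable is resampled $T$ times.
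\end{proposition}
\begin{proof}
The witness tree of the $T$-th resampling of a variable has at least $T$ nodes. By the witness tree lemma of~\cite{MT}, a given tree with $j$ nodes occurs with probability at most $q^j$. There are at most $N(ed)^j$ possible trees with $j$ nodes. Sum over $j\ge T$.
\end{proof}

\begin{lemma}\label{lem:coupon}
Let $y\ge y_0\ge y_1\ge\cdots$ be random nonnegative integers, with $y$ fixed. Suppose that, given the past, $y_{i+1}<y_i$ with probability at least $\alpha y_i$. Then $\Pr(y_N\ge j)\le\binom yje^{-\alpha jN}$ for all $j\ge1$.
\end{lemma}
\begin{proof}
The conditional expectation of $\binom{y_{i+1}}j$ is at most $\binom{y_i}j-\alpha y_i\binom{y_i-1}{j-1}=(1-\alpha j)\binom{y_i}j$. Iterate and apply Markov's inequality.
\end{proof}

\subsection{List-Coloring with Bounded Average Color-Degree}

The following was proved independently by Glock and Sudakov and by Kang and Kelly.

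\begin{proposition}[{\cite[Theorem 1.3]{GS}; \cite{KaKe}}]\label{prop:gs}
For every $\eps>0$ and all sufficiently large $d$, the following holds. If a graph has lists $P(v)$ such that, for every $v$,
\[
|P(v)|\ge(1+\eps)d\qquad\text{and}\qquad\frac1{|P(v)|}\sum_{c\in P(v)}|\{u\in N(v):c\in P(u)\}|\le d,
\]
then it has a proper coloring from these lists.
\end{proposition}

\section{Two Sharp Palette Sparsification Theorems}

In the following statements, the sets $L(v)$ are independent, and $L(v)$ is a uniformly random subset of $S(v)$ of size $\min\{\ell,|S(v)|\}$.

\begin{theorem}\label{thm:main}
Let $G$ have at most $n$ vertices, and let $|S(v)|\ge\deg(v)+1$ for every $v$. Then
\[
\Pr(G\text{ is $L$-colorable})\ \ge\ \exp(-ne^{-\ell})-o(1),
\]
where the error term tends to $0$ as $n\to\infty$, uniformly in $G$, $S$ and $\ell$.
\end{theorem}

\begin{theorem}\label{thm:eps}
For every $\eps>0$ there is a $C$ with the following property. Let $G$ have $n\ge2$ vertices and nonempty lists with $|S(v)|\ge(1+\eps)\deg(v)$. If $\ell\ge C\sqrt{\ln n}$, then $G$ is $L$-colorable with probability at least $1-1/n$.
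\end{theorem}

Theorem~\ref{thm:main} also controls small failure probabilities.

\begin{corollary}\label{cor:tail}
In the setting of Theorem~\ref{thm:main}, the probability $f$ that $G$ is not $L$-colorable is at most $(1+o(1))ne^{-\ell}$, where the error term tends to $0$ as $\ell\to\infty$, uniformly in $n$, $G$ and $S$.
\end{corollary}
\begin{proof}
We may assume $n<e^\ell$. Take $N=\lceil e^\ell/n\rceil$ disjoint copies of the instance, so that $x:=Nne^{-\ell}\in[1,2]$. Theorem~\ref{thm:main} gives $e^{-fN}\ge(1-f)^N\ge e^{-x}-o(1)$. Hence $fN\le(1+o(1))x$.
\end{proof}

\subsection{Warm Up: Palette Sparsification for $(1+\eps)\deg$ List-Coloring}

We prove a more general statement, which we will also need for Theorem~\ref{thm:main}.

\begin{lemma}\label{lem:load}
For every $\delta\in(0,1)$ there is a $C$ with the following property. Let $n\ge2$, $t=\lceil C\sqrt{\ln n}\rceil$ and $B=20/\delta$. Suppose an instance has at most $n$ vertices, each with $s(v)\ge3t$ and $\lambda_B(v)\le1-\delta$. Then, with probability at least $1-1/n$, it can be colored from independent uniform samples of size $3t$.
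\end{lemma}
\begin{proof}
Let $P(v)$ contain each color of $S(v)$ independently with probability $t/s(v)$, and let $Q(v)$ be an independent uniform $t$-subset of $S(v)$. Put $P'(v):=\{c\in P(v):\mu(v,c)\le B\}$. Call $v$ \emph{ordinary} if
\[
|P(v)|\le2t,\qquad|P'(v)|\ge(1-0.1\delta)t,\qquad\sum_{c\in P'(v)}\mu(v,c)\le(1-0.9\delta)t,
\]
and \emph{exceptional} otherwise. At most $s(v)/B$ colors have $\mu(v,c)>B$, so $\E|P'(v)|\ge(1-\delta/20)t$. The last sum has mean at most $t\lambda_B(v)\le(1-\delta)t$ and terms at most $B$. By Proposition~\ref{prop:chernoff}, the vertices are exceptional independently, each with probability at most $\rho=e^{-\Omega_\delta(t)}$.

We only use $Q(v)$ and, when $|P(v)|\le2t$, the set $P(v)$. These colors form a set of size at most $3t$ whose law is invariant under permutations of $S(v)$, so it can be coupled to lie inside a uniform $3t$-subset.

Color the exceptional vertices greedily from the lists $Q$. If $v$ has $j$ exceptional neighbors, it gets stuck with conditional probability at most $\binom jt/\binom{s(v)}t$. Since $\E\binom jt\le\binom{\deg(v)}t\rho^t$, it gets stuck with probability at most $\rho^t$.

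Now condition on $P(v)$ for an ordinary vertex $v$, and consider two events.
\begin{enumerate}[label=(\roman*)]
\item \emph{More than $0.1\delta t$ exceptional neighbors $u$ have $Q(u)\cap P'(v)\neq\emptyset$.} Neighbors have this property independently, and the expected number that do is at most $\rho t\sum_{c\in P'(v)}\mu(v,c)\le\rho t^2$. So the event has probability at most $(\rho t^2)^{0.1\delta t}$.
\item \emph{The sum $\sum_{c\in P'(v)}|\{u\in N(v):c\in P(u)\}|$ exceeds $(1-0.8\delta)t^2$.} This is a sum of independent indicators with mean at most $(1-0.9\delta)t^2$. So the event has probability $e^{-\Omega_\delta(t^2)}$.
\end{enumerate}
For large $C$, each of these three failure probabilities is at most $n^{-4}$. Hence, with probability at least $1-1/n$, no failure occurs at any vertex.

Remove from each $P'(v)$ the colors used on exceptional neighbors. Every ordinary vertex keeps at least $(1-0.2\delta)t$ colors, and its average color-degree is at most $(1-0.8\delta)t/(1-0.2\delta)\le(1-0.6\delta)t$. Proposition~\ref{prop:gs} now colors the ordinary vertices.
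\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:eps}]
Vertices with $|S(v)|\le\ell$ keep their entire lists, so they can be colored greedily at the end. The others have load at most $1/(1+\eps)$ by~\eqref{eq:load}, and Lemma~\ref{lem:load} applies to them.
\end{proof}

\subsection{Optimality of the Bounds}

\begin{proposition}
For $G=K_n$ and $S(v)=\{1,\dots,n\}$, the probability of being $L$-colorable is $\exp(-ne^{-\ell})+o(1)$.
\end{proposition}
\begin{proof}
The lower bound is Theorem~\ref{thm:main}. For the upper bound we may assume $\ell=\ln n+O(1)$, by monotonicity. A coloring requires every color to be sampled. The number of unsampled colors has $j$-th factorial moment
\[
n(n-1)\cdots(n-j+1)\left(\tbinom{n-j}\ell\big/\tbinom n\ell\right)^n=(1+o(1))(ne^{-\ell})^j,
\]
so it is asymptotically Poisson with mean $ne^{-\ell}$.
\end{proof}

Theorem~\ref{thm:eps} is tight by the example of~\cite{AA}. Take disjoint copies of $K_{\ell+1}$ with a common palette of $\lceil(1+\eps)\ell\rceil$ colors. All vertices of a given copy sample the same set with probability $e^{-O_\eps(\ell^2)}$. If $\ell$ is a small multiple of $\sqrt{\ln n}$, then w.h.p.\ this happens in some copy, and that copy cannot be colored.

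\section{Palette Sparsification for $(\deg+1)$ List-Coloring}

This section proves Theorem~\ref{thm:main}. We begin with two reductions.

It suffices to treat $|\ell-\ln n|\le C_0$ for each fixed $C_0$. Indeed, for smaller $\ell$ the claimed bound is at most $\exp(-e^{C_0})$. A larger $\ell$ can be lowered to $\lfloor\ln n+C_0\rfloor$, which changes the bound by at most $e^{1-C_0}$. So from now on $e^{-\ell}=\Theta(1/n)$, and $n$ is large.

Next, repeatedly delete vertices of degree less than $\ell$. They can be colored greedily at the end, in reverse order. In the remaining graph, replace each list by a random subset of size $\deg(v)+1$ and condition on these subsets. We may thus assume
\[
D(v):=|S(v)|=\deg(v)+1>\ell\qquad\text{for all }v.
\]
The symbol $D(v)$ always refers to this original instance $G$, while $s(v)$ refers to the instance under discussion. We fix
\[
\xi:=10^{-5},\qquad\eta:=\xi^3,\qquad M:=e^{\sqrt\ell}.
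\]

\subsection{A Graph Decomposition}

We use a variant of the decompositions in~\cite{HSS,ACK,AA}. It has the additional property that no outside vertex resembles the members of an almost-clique.

\begin{definition}
In an instance, a vertex $z$ is \textbf{$\gamma$-dense} if it has at least $(1-\gamma)s(z)$ neighbors $u$ with $s(u)\le(1+\gamma)s(z)$ and $|N(u)\cap N(z)|\ge(1-\gamma)s(z)$. These neighbors are its \emph{friends}.
\end{definition}

\begin{lemma}\label{lem:decomp}
The vertices of $G$ can be partitioned into a set $W$ containing no $\eta$-dense vertex and sets $K$, called \textbf{almost-cliques}, each of which satisfies the following with $m=|K|$.
\begin{enumerate}[label=(\roman*)]
\item Every $v\in K$ has $|N[v]\sd K|\le2\xi m$, and the average $\beta(K)$ of $|N[v]\sd K|$ over $v\in K$ is at most $8\eta m$.
\item Every $u\notin K$ has at least $\xi m/4$ non-neighbors in $K$ or satisfies $D(u)\ge(1+\xi/4)m$.
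\end{enumerate}
\end{lemma}
\begin{proof}
For an $\eta$-dense vertex $z$, let $D=D(z)$ and $K_z:=\{u:|N[u]\sd N[z]|\le\xi D\}$. Each friend $u$ has $|N[u]\sd N[z]|\le3\eta D$, so it lies in $K_z$, and it has at most $2\eta D$ neighbors outside $N[z]$. Each vertex of $K_z\setminus N[z]$ is adjacent to at least $(1-\eta-\xi)D\ge2D/3$ friends. Counting edges gives $|K_z\setminus N[z]|\le3\eta D$. Thus $|K_z\sd N[z]|\le4\eta D$, and at most $4\eta D$ members of $K_z$ are not friends.

By the triangle inequality, $|N[v]\sd K_z|$ is at most $(\xi+4\eta)D$ for members and at most $7\eta D$ for friends, which gives (i). For $u\notin K_z$ it is at least $(\xi-4\eta)D\ge0.9\xi m$. Since $D(u)=m+|N[u]\sd K_z|-2|K_z\setminus N[u]|$, we get (ii).

Suppose $K_z$ meets $K_{z'}$, and let $D^*=\max\{D(z),D(z')\}$. Then $|N[z]\sd N[z']|\le2\xi D^*$, so $z$ and $z'$ have a common friend. Hence $|N[z]\sd N[z']|\le6\eta D^*$, and so $z'\in K_z$. We therefore obtain disjoint almost-cliques by repeatedly selecting $K_z$ for an $\eta$-dense vertex $z$ that is not yet covered.
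\end{proof}

We call the vertices of $W$ \emph{sparse}. An almost-clique $K$ of size $m$ is \textbf{tight} if
\[
\beta(K)\le\ell^{0.9}+m/\ell^4,
\]
and \textbf{loose} otherwise. We color $G$ in three steps.
\begin{enumerate}[label=\textbf{Step \arabic*.},leftmargin=*]
\item Color a few vertices so as to create slack in the loose almost-cliques.
\item Color the rest of $W$.
\item Color the loose almost-cliques one by one, and then the tight ones.
\end{enumerate}
Everything before the tight almost-cliques will succeed w.h.p. The term $\exp(-ne^{-\ell})$ comes from the tight almost-cliques alone, and their samples are not touched until their turn.

\subsection{Random Trials}\label{sec:trials}

A partial coloring of $G$ is \textbf{$\theta$-thin} if every vertex $v$ has at most $\theta D(v)$ colored neighbors. A \textbf{working instance} is a sub-instance of the residual instance of an $(\eta/4)$-thin coloring. In a working instance, $s(v)\ge(1-\eta/4)D(v)$.

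\begin{quote}
\textbf{A $p$-trial on an instance.} Order the vertices by non-increasing list size. Each vertex independently becomes \emph{active} with probability $p$ and then \emph{picks} a uniform color from its list. It \emph{keeps} this color unless an earlier neighbor picked the same one.
\end{quote}
By the choice of order, for every vertex $x$ and color $c$,
\begin{equation}\label{eq:earlier}
\Pr(\text{some earlier neighbor of $x$ picks }c)\le p\deg(x)/s(x)\le p .
\end{equation}

Fix a partition of each neighborhood $N_G(v)$ into at most $2D(v)/\ell$ \emph{blocks} of size at most $\ell$. Put $\theta(p):=12/\ln(1/p)$, and call a trial \textbf{calm} if every block has at most $\theta(p)\ell/2$ active vertices. A given block violates this with probability at most $2^\ell p^{\theta(p)\ell/2}\le e^{-5\ell}$, so a trial is calm with probability $1-O(n^{-3})$. In a calm trial every $v$ has at most $\theta(p)D(v)$ active neighbors. In particular, a list in a working instance loses at most a $2\theta(p)$ fraction of its colors.

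\begin{lemma}\label{lem:resample}
Consider a $p$-trial on a working instance whose vertices all have $D(v)\le M$. Suppose each vertex has at most one bad event, which is determined by the choices within distance $3$ of it and has probability at most $\exp(-\ell^{2/3})$. Then w.h.p.\ we can find a calm outcome avoiding all bad events while each vertex makes $O(\sqrt\ell)$ picks.
\end{lemma}
\begin{proof}
Add a bad event for each block. There are $O(n^2)$ events, each involving at most $M^3$ vertices, and each vertex is involved in at most $M^3+M$ events. In Proposition~\ref{prop:mt} we thus have $d\le2M^6$ and $eqd\le\exp(-\ell^{2/3}/2)$. Take $T=\lceil\sqrt\ell\rceil$.
\end{proof}

\paragraph{Where the Random Colors Come From.} In Steps 1 and 2, each vertex outside the tight almost-cliques requests $O(\sqrt\ell)$ uniform colors from its current list in a working instance. Some of these are required to be distinct. We serve the requests by rejection sampling from independent uniform draws from the original list. Each draw is rejected with conditional probability at most $\eta$. So a vertex needs more than $\lfloor\ell/2\rfloor$ draws with probability at most $2^{\ell/2}\eta^{\ell/4}=O(n^{-2})$, and w.h.p.\ no vertex does.

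For Step 3, each vertex of an almost-clique has an independent \emph{final sample}, which is a uniformly random sequence of distinct colors from its original list. Its length is $\lceil\ell/2\rceil$ in a loose almost-clique and $\ell$ in a tight one. By symmetry, the first $\lfloor\ell/2\rfloor$ draws of $v$ (if it has draws) and its final sample (if it has one) can be coupled to lie inside $L(v)$.

\subsection{Creating Slack in Loose Almost-Cliques}

Let $K$ be the uncolored part of an almost-clique, in an instance that contains it, and let $m=|K|$. For $v\in K$ put
\[
a(v):=|K\setminus N[v]|,\qquad b(v):=s(v)-(m-a(v)).
\]
Thus $b(v)$ is the slack of $v$ plus its number of neighbors outside $K$. Let $\bar a$ and $\beta$ be the averages of $a(v)$ and $a(v)+b(v)$ over $K$. Before anything is colored, $\beta=\beta(K)$.

An $o(1)$-thin coloring colors only an $o(1)$ fraction of an almost-clique, as one sees by counting edges inside it. So after such a coloring, Lemma~\ref{lem:decomp} gives:
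\begin{enumerate}[label=(A\arabic*)]
\item $a(v)+b(v)\le3\xi m$ and $|D(v)-m|\le3\xi m$ for all $v\in K$;
\item $\beta\le9\eta m$;
\item every $u\notin K$ has at least $\xi m/5$ non-neighbors in $K$ or satisfies $s(u)\ge(1+\xi/5)m$.
\end{enumerate}

\begin{lemma}\label{lem:slack}
Suppose $K$ satisfies (A1)--(A3) in a working instance, $\beta>0$, and $p=o(1)$. Then there are at least $\xi m/100$ vertices $v\in K$ with the following property. The probability that a $p$-trial is calm and leaves $v$ uncolored with slack less than $p^5\beta$ is at most $2\exp(-p^5\beta)$.
\end{lemma}
\begin{proof}
A \emph{witness} for $(v,c)$ is a single vertex of $N(v,c)$ if $c\notin S(v)$, and a non-adjacent pair in $N(v,c)$ if $c\in S(v)$. If the vertices of a witness keep $c$, then $v$ gains a unit of slack. The \emph{weight} of a witness is the product of $1/s(x)$ over its vertices $x$. Let $\phi(v,c)$ be the largest total weight of the witnesses contained in a set $X\subseteq N(v,c)$ with $w(X)\le4$. Put $\Phi(v):=\sum_c\phi(v,c)$ and $\tau:=p^2\beta$.

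\smallskip\noindent\textbf{Vertices with $\Phi(v)\ge\tau$ have the property.}
For each $c$ fix an optimal set $X$. Let $\pi_c\ge p^2\phi(v,c)$ be the expected number of witnesses in $X$ all of whose vertices pick $c$, and let $\Pi:=\sum_c\pi_c\ge p^4\beta$. Let $Z_c$ indicate that some witness in $X$ picks $c$. Let $Y_c$ indicate that some witness in $X$ picks $c$ together with an earlier neighbor of one of its vertices.

The events that a given witness is exactly the set of vertices of $X$ picking $c$ are disjoint, so $\E Z_c\ge(1-4p)\pi_c$. By~\eqref{eq:earlier}, $\E Y_c\le2p\pi_c$. Both families are negatively associated. Hence $\sum_cZ_c\ge\Pi/2$ and $\sum_cY_c\le\Pi/4$, except with probability $2e^{-\Omega(\Pi)}$. In that case $v$ gains slack at least $\Pi/4\ge p^5\beta$.

We may therefore assume that $\Phi(v)<\tau$ for all but $\xi m/100$ vertices of $K$.

\smallskip\noindent\textbf{Then $K$ is nearly a clique with nearly equal lists.}
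By (A1), all lists in $K$ have size $(1\pm3\xi)m$, so $w(K)\le2$. Taking $X=K\cap N(v,c)$ in the definition of $\phi$ gives, for $v\in K$,
\begin{equation}\label{eq:phi}
\sum_{x\in K\cap N(v)}|S(x)\setminus S(v)|\le2m\Phi(v),\qquad\sum_{xy}|S(x)\cap S(y)\cap S(v)|\le4m^2\Phi(v),
\end{equation}
where $xy$ ranges over the non-edges in $K\cap N(v)$. Each such non-edge satisfies
\[
|S(x)\cap S(y)\cap S(v)|+|S(x)\setminus S(v)|+|S(y)\setminus S(v)|\ge s(x)+s(y)-s(v)\ge m/2 .
\]
So $K\cap N(v)$ contains at most $12m\Phi(v)$ non-edges. Each of the $\bar am/2$ non-edges of $K$ lies in $N(v)$ for at least $m/2$ vertices $v\in K$ with $\Phi(v)<\tau$. Double counting gives $\bar a=O(\tau)$.

Let $K^\circ$ consist of the $v\in K$ with $\Phi(v)<\tau$, $a(v)\le100\bar a/\xi$ and $a(v)+b(v)\le\xi m/100$. By Markov's inequality and (A2), $|K\setminus K^\circ|\le3\xi m/100$. For $v\in K^\circ$, we have $a(v)=O(\tau)$, and so~\eqref{eq:phi} gives
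\begin{equation}\label{eq:disc}
\sum_{x\in K}|S(x)\setminus S(v)|=O(m\tau).
\end{equation}
The average list size in $K$ is $m+\beta-2\bar a$. Thus $s(v)\ge m+\beta-O(\tau)$, and $b(v)\ge\beta/2$ for all $v\in K^\circ$.

Summing~\eqref{eq:disc} over $K^\circ$ and exchanging the roles of $v$ and $x$, we find that at least half of the vertices $v\in K^\circ$ satisfy $\sum_{x\in K^\circ}|S(v)\setminus S(x)|=O(m\tau)$. We show that every such $v$ has the required property. Call a color of $S(v)$ \emph{rare} if it is missing from more than $\xi m/100$ lists in $K^\circ$. There are $O(\tau)$ rare colors.

\smallskip\noindent\textbf{Slack from outside neighbors.}
If $v$ already has slack at least $\beta/4$, we are done. Otherwise it has at least $\beta/4$ neighbors outside $K$. Let $U$ be the set of those with at least $\xi m/5$ non-neighbors in $K$, and put $\nu(c):=w(U\cap N(v,c))$.

Suppose $c\in S(v)$ is not rare. Then all but $\xi m/20$ vertices of $K\setminus\{v\}$ lie in $N(v,c)$. So each vertex of $U$ has at least $\xi m/10$ non-neighbors in $K\cap N(v,c)$. Let $X$ consist of $K\cap N(v,c)$ and a subset of $U\cap N(v,c)$ of weight between $\min\{1,\nu(c)\}$ and $2$. This choice shows that $\phi(v,c)\ge(\xi/20)\min\{1,\nu(c)\}$.

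Let $T\subseteq S(v)$ consist of the rare colors and those with $\nu(c)\ge1$, and let $S^*:=S(v)\setminus T$. Since $\Phi(v)<\tau$,
\[
|T|=O(\tau)\qquad\text{and}\qquad\sum_{u\in U}\frac{|S(u)\cap S^*|}{s(u)}=\sum_{c\in S^*}\nu(c)=O(\tau).
\]
So all but $O(\tau)$ vertices of $U$ have at least half of their list outside $S^*$. An outside neighbor $u\notin U$ has $s(u)\ge(1+\xi/5)m$ by (A3), whereas $s(v)\le(1+\xi/100)m$. Altogether, at least $\beta/5$ neighbors $u$ of $v$ have at least a $\xi/10$ fraction of their list outside $S^*$.

Expose the trial in its order. Call such a neighbor $u$ a success if it keeps a color outside $S^*$, or if more than $\theta(p)D(u)$ of its earlier neighbors are active. The second alternative never occurs in a calm trial. Given the past, $u$ is a success with probability at least $p(\xi/10-2\theta(p))\ge p\xi/20$. Thus there are $\Omega(p\beta)$ successes, except with probability $e^{-\Omega(p\beta)}$. In a calm trial these neighbors are colored, and together they remove at most $|T|=O(p^2\beta)$ colors from $S(v)$. So $v$ gains slack $\Omega(p\beta)$.
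\end{proof}

We can now carry out Step 1. For a set of size $m$, put $g(m):=\lceil\sqrt\ell+m/M\rceil$.

\begin{lemma}\label{lem:step1}
W.h.p.\ we obtain an $o(1)$-thin coloring that leaves the tight almost-cliques uncolored and has the following property. Let $K$ be the uncolored part of a loose almost-clique, and let $m=|K|$. Extend the coloring in any way, using the lists $L$, to further vertices outside $K$ and outside the tight almost-cliques. Then at least $\xi m/200$ vertices of $K$ have $b(v)\ge g(m)$.
\end{lemma}
\begin{proof}
Call a loose almost-clique \emph{large} if its size exceeds $\exp(\ell^{1/3})$, and \emph{small} otherwise. We use one trial for each kind.

First run a $p$-trial with $p=\exp(-\ell^{1/4})$ on $G$ minus the tight almost-cliques. W.h.p.\ it is calm. A large loose $K$ has $p^5\beta(K)\ge p^5|K|/\ell^4\ge\max\{\ell^2,g(|K|)\}$. By Lemma~\ref{lem:slack} and a union bound, w.h.p.\ in every large loose $K$ at least $\xi|K|/100$ vertices are either colored or have slack at least $g(|K|)$.

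This trial does little harm to a small loose $K$. There are $|K|\beta(K)$ pairs $(v,u)$ with $v\in K$ and $u\in N_G[v]\sd K$, and each vertex is in at most $|K|$ of them. By Proposition~\ref{prop:chernoff}, the probability that half of these pairs contain an active vertex is at most $(4ep)^{\beta(K)/2}=n^{-\omega(1)}$. Each remaining pair still contributes to $a(v)+b(v)$. So w.h.p.\ every small loose almost-clique still has $\beta\ge\ell^{0.9}/2$.

Next consider a $p$-trial with $p=\ell^{-0.01}$ on the sub-instance of uncolored vertices that lie outside the tight almost-cliques and have $D(v)\le M$. For each vertex that Lemma~\ref{lem:slack} provides in a small loose almost-clique, let the bad event be that it stays uncolored with slack less than $\ell^{0.85}/2$. This has probability at most $2\exp(-\ell^{0.85}/2)+O(n^{-3})$. By Lemma~\ref{lem:resample}, w.h.p.\ we find a calm outcome that avoids all these events.

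The slack just obtained ignores neighbors $u$ with $D(u)>M$. If $v$ lies in a small almost-clique, such a neighbor has $L(u)\cap S(v)\ne\emptyset$ with probability at most $\ell D(v)/M$. The probability that at least $4\sqrt\ell$ neighbors do so is at most $(\ell D(v)^2/M)^{4\sqrt\ell}=e^{-(4-o(1))\ell}$. So w.h.p.\ these neighbors cost each such $v$ at most $4\sqrt\ell$ colors, and $\ell^{0.85}/2-4\sqrt\ell\ge g(m)$.

Both trials are calm, so the coloring is $o(1)$-thin and colors only an $o(1)$ fraction of each almost-clique. Since slack never decreases and $b(v)$ is at least the slack of $v$, the lemma follows.
\end{proof}

\subsection{Coloring Sparse Vertices}

Our goal in Step 2 is to bring all loads in $W$ below $1$ by a constant, so that Lemma~\ref{lem:load} applies.

For a non-isolated vertex $v$ of an instance, define a random triple $(u,c,x)$ as follows. Choose $u\in N(v)$ uniformly, then $c\in S(u)$ uniformly, and then $x\in N(v,c)$ with probability proportional to $1/s(x)$. A possible triple has probability
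\begin{equation}\label{eq:triple}
\frac1{\deg(v)\,s(u)\,s(x)\,\mu(v,c)},
\end{equation}
which is symmetric in $u$ and $x$. We think of $u$ and $x$ as two random competitors for a color. The next lemma says that they are often non-adjacent.

\begin{lemma}\label{lem:structure}
There is a constant $\zeta\in(0,1)$ with the following property. If an instance has no $(\eta/2)$-dense vertex and all its lists have size at least $1/\zeta$, then every $v$ with $\lambda_\infty(v)\ge1-\zeta$ satisfies $\Pr(x\notin N[u])\ge\zeta$.
\end{lemma}
\begin{proof}
Suppose not, and take counterexamples with $\zeta\to0$. Asymptotic notation in this proof refers to that limit. Write $\mu(c)=\mu(v,c)$. The color $c$ has distribution $\mu(\cdot)/\deg(v)$. Since $\deg(v)\ge\lambda_\infty(v)s(v)$, we get
\[
\Pr(c\in S(v))=1-o(1)\qquad\text{and}\qquad\E\big[\ind_{c\in S(v)}/\mu(c)\big]\le s(v)/\deg(v)=1+o(1).
\]
Also $\Pr(c\in S(v),\,x=u)=\E[\ind_{c\in S(v)}/(s(u)\mu(c))]=o(1)$. So the event $\mathcal E=\{c\in S(v),\ x\in N(u)\}$ has probability $1-o(1)$.

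Let $\rho:=|S(u)\cap S(x)|/s(x)\in(0,1]$. Summing~\eqref{eq:triple} over $c$ first gives
\[
\E\big[\ind_{x\in N(u)}\,\mu(c)/\rho\big]\le\frac1{\deg(v)}\sum_{u\in N(v)}\frac{\deg(u)}{s(u)}\le1 .
\]
Hence $\E[\ind_{\mathcal E}(\mu(c)/\rho+1/\mu(c)-2)]\le o(1)$. The quantity in parentheses is at least $\mu(c)+1/\mu(c)-2\ge0$. It follows that $\mu(c)\to1$ and $\rho\to1$ in probability. By symmetry, $|S(u)\cap S(x)|/s(u)\to1$ in probability as well.

So there is a $\gamma=o(1)$ such that, with probability at least $1-\gamma^3$, the triple is \emph{good}, meaning that
\[
x\in N(u),\qquad|\mu(c)-1|\le\gamma,\qquad|S(u)\sd S(x)|\le\gamma\min\{s(u),s(x)\}.
\]
For $y\in N(v)$, let $N^*(y)$ be the set of $y'\in N(v)$ such that the first and third conditions hold for $(u,x)=(y,y')$. For any $y'$, by~\eqref{eq:triple},
\begin{equation}\label{eq:atom}
\Pr(\text{good},\ x=y'\mid u=y)\le\frac{|S(y)\cap S(y')|}{(1-\gamma)s(y)s(y')}\le\frac1{(1-\gamma)s(y)} .
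\end{equation}
Call $y$ \emph{typical} if $\Pr(\text{good}\mid u=y)\ge1-\gamma$. By~\eqref{eq:atom}, a typical $y$ has $|N^*(y)|\ge(1-\gamma)^2s(y)$.

By Markov's inequality and symmetry, $x$ is typical with probability at least $1-\gamma^2$. So some $z\in N(v)$ satisfies $\Pr(\text{good, $x$ typical}\mid u=z)\ge1-\gamma$. This $z$ is typical, and by~\eqref{eq:atom} the set $N^*(z)$ contains at least $(1-\gamma)^2s(z)$ typical vertices. Let $y$ be any one of them.

The set $C:=\{c\in S(z):\mu(c)\le1+\gamma\}$ has size at least $(1-\gamma)s(z)$. Every $y'\in N^*(y)\cup N^*(z)$ has $|S(y')\sd S(z)|\le3\gamma s(z)$. Therefore
\[
(1+\gamma)s(z)\ge\sum_{c\in C}\mu(c)\ge\sum_{y'\in N^*(y)\cup N^*(z)}\frac{|S(y')\cap C|}{s(y')}\ge(1-O(\gamma))\,|N^*(y)\cup N^*(z)| .
\]
Both $N^*(y)$ and $N^*(z)$ have size at least $(1-O(\gamma))s(z)$, so their intersection does too. Also $s(y)\le(1+\gamma)s(z)$. Thus $z$ is $O(\gamma)$-dense, a contradiction.
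\end{proof}

A working instance contained in $W$ has no $(\eta/2)$-dense vertex, since such a vertex would be $\eta$-dense in $G$. So Lemma~\ref{lem:structure} applies to it. We use this to lower loads. When $x$ takes a color away from $v$ but not from $u$, the vertex $u$ starts to compete for a color that $v$ no longer has.

\begin{lemma}\label{lem:gain}
Let $p\in(0,1)$ and $B\ge1$ be constants, with $\theta(p)\le\zeta/200$. Let $v$ be a vertex of a working instance contained in $W$. The probability that a $p$-trial is calm and leaves $v$ uncolored with $\lambda_B(v)>1-p\zeta^2/80$ is at most $2e^{-\Omega(s(v))}$, where the implied constant depends on $p$ and $B$.
\end{lemma}
\begin{proof}
If initially $\lambda_B(v)\le1-\zeta/20$, then after a calm trial the load is at most $(1-\zeta/20)(1-2\theta(p))^{-2}\le1-\zeta/40$, and we are done. So assume $\lambda_B(v)>1-\zeta/20$. Call a pair $(u,c)$ with $u\in N(v,c)$ \emph{regular} if
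\[
c\in S(v),\qquad\zeta/10\le\mu(v,c)\le2B,\qquad\mu(u,c)\le5/\zeta .
\]

We bound the probability that the random pair $(u,c)$ is not regular. If $c\notin S(v)$ or $\mu(v,c)>2B$, then at least half of $\mu(v,c)$ is omitted from the sum defining $\lambda_B(v)$. So such colors have total probability at most $2(1-\lambda_B(v))\le\zeta/10$. The colors of $S(v)$ with $\mu(v,c)<\zeta/10$ have total probability at most $\zeta s(v)/(10\deg(v))\le\zeta/5$. By Markov's inequality, $\Pr(\mu(u,c)>5/\zeta)\le\zeta/5$. With Lemma~\ref{lem:structure}, we conclude that with probability at least $\zeta/2$ the pair $(u,c)$ is regular and $x\notin N[u]$.

For each regular pair choose $X(u,c)\subseteq N(v,c)\setminus N[u]$ of weight between $\min\{1,w(N(v,c)\setminus N[u])\}$ and $2$. Then $w(X(u,c))\ge(\zeta/10)\Pr(x\notin N[u]\mid u,c)$, and so
\[
\Sigma:=\sum_{(u,c)\text{ regular}}\frac{w(X(u,c))}{s(u)}\ \ge\ \frac{\zeta^2}{20}\deg(v)\ \ge\ \frac{\zeta^2}{40}s(v).
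\]

Now run the trial. Let $Z$ be the sum of $1/s(u)$ over the regular pairs $(u,c)$ for which $u$ is inactive and some vertex of $X(u,c)$ picks $c$. Then $\E Z\ge(1-p)^2p\Sigma\ge0.9p\Sigma$. The variable $Z$ depends only on the choices in $N(v)$. Changing one of these affects the terms of one vertex and of two colors, so it changes $Z$ by at most $4B+1$. By Proposition~\ref{prop:mcd}, $Z\ge0.8p\Sigma$ except with probability $e^{-\Omega(s(v))}$.

Let $Y$ be the sum of $1/s(u)$ over the regular pairs $(u,c)$ for which some $x\in X(u,c)$ picks $c$, and a neighbor of $u$ or an earlier neighbor of $x$ also picks $c$. By~\eqref{eq:earlier} and since $p\le\theta(p)\le\zeta/200$, we have $\E Y\le p\Sigma(5p/\zeta+p)\le p\Sigma/20$. Grouped by color, $Y$ is a sum of negatively associated variables in $[0,2B]$. So $Y\le0.3p\Sigma$ except with probability $e^{-\Omega(s(v))}$.

Use primes for the residual instance. If $(u,c)$ is counted by $Z$ but not by $Y$, then $u$ is uncolored and $c\in S'(u)\setminus S'(v)$. Hence~\eqref{eq:load} gives $s'(v)\lambda'_B(v)\le\deg'(v)-(Z-Y)$. It follows that $\lambda_B'(v)\le1-p\Sigma/(2s(v))\le1-p\zeta^2/80$.
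\end{proof}

\begin{lemma}\label{lem:step2}
W.h.p.\ the coloring from Step 1 extends to all of $W$, using $O(\sqrt\ell)$ requests per vertex.
\end{lemma}
\begin{proof}
Choose constants in the following order. Take $p_1$ with $\theta(p_1)\le\min\{\zeta/200,\eta/20\}$, and put $\delta_1:=p_1\zeta^2/80$. Take $p_2\le p_1$ with $\theta(p_2)\le\delta_1/20$, and put $\delta:=p_2\zeta^2/160$ and $B:=20/\delta$. All loads below are computed among the uncolored vertices of $W$.

Run a $p_1$-trial on the uncolored part of $W$. By Lemma~\ref{lem:gain} and a union bound, w.h.p.\ it is calm and every uncolored $v$ with $D(v)>\ell^2$ has $\lambda_B(v)\le1-\delta_1$.

Next consider a $p_2$-trial on the uncolored vertices of $W$ with $D(v)\le M$. By Lemmas~\ref{lem:gain} and~\ref{lem:resample}, w.h.p.\ we find a calm outcome in which every uncolored $v$ with $D(v)\le\ell^2$ has load at most $1-2\delta$ within this sub-instance. Restoring the neighbors with $D(u)>M$ adds at most $2\ell^2/M=o(1)$ to that load. The vertices with $D(v)>\ell^2$ now have load at most $(1-\delta_1)(1-\delta_1/10)^{-2}\le1-\delta$.

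The coloring is still $(\eta/4)$-thin, and all loads are at most $1-\delta$. Lemma~\ref{lem:load} finishes the proof.
\end{proof}

\subsection{Coloring Almost-Cliques}

We turn to Step 3. Let $K$ be the uncolored part of the almost-clique whose turn has come, let $m=|K|$, and condition on the coloring so far. In this subsection $S(v)$ is the original list, $A(v)$ is the current list, and $L^*(v)$ is the final sample, which is independent of the past. We have
\[
|A(v)|=m-a(v)+b(v),\quad b(v)\ge0,\quad a(v)\le3\xi m,\quad|D(v)-m|\le3\xi m,\quad\bar a\le9\eta m .
\]
In particular $m\ge\ell/2$.

\subsubsection*{The Search Procedure}

Fix an order $v_1,\dots,v_m$ of $K$, to be specified later. The procedure runs in stages $k=m,m-1,\dots,1$ and \emph{reveals} the final samples one color at a time. At the start of stage $k$ it has a proper coloring $\sigma$ of $\{v_{k+1},\dots,v_m\}$ with $\sigma(v)\in L^*(v)\cap A(v)$.

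A color is \emph{single} if $\sigma$ uses it on exactly one vertex of $K$, and \emph{shared} if $\sigma$ uses it on more than one. The \emph{excess} is the number of colored vertices of $K$ minus the number of colors used on them. Draw an arc $x\to y$ if $\sigma(y)$ is single, lies in $A(x)$, and has been revealed by $x$.

A vertex $v$ is \emph{reachable} if there is a directed path from $v_k$ to $v$, possibly of length zero. We fix one such path when $v$ first becomes reachable in the stage. Let $\sigma_v$ be obtained by giving each vertex of the path the color of its successor and uncoloring $v$. This coloring is proper, because only single colors are moved. Define the set of \emph{free} colors of $v$ by
\[
F(v):=\begin{cases}\{c\in A(v):c\text{ is not used in }K\}&\text{if the excess is at least }a(v),\\
\{c\in A(v):\sigma_v\text{ does not use $c$ on }N(v)\cap K\}&\text{otherwise.}\end{cases}
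\]

\begin{quote}
\textbf{Stage $k$.} Repeat the following.
\begin{enumerate}
\item If a reachable vertex $v$ has revealed a color of $F(v)$, pass to $\sigma_v$, give $v$ that color, and end the stage.
\item Otherwise, if some reachable vertex has an unrevealed color, let it reveal its next color.
\item Otherwise, \textbf{abort}.
\end{enumerate}
\end{quote}

The excess grows by at most one in a stage, and only if it is below $a(v)$. So the excess, and hence the number of shared colors, never exceeds $3\xi m$. With $a_k(v):=|\{v_1,\dots,v_{k-1}\}\setminus N[v]|$, we claim that
\begin{equation}\label{eq:free}
|F(v)|\ge k+b(v)-a_k(v).
\end{equation}
In the first case of the definition, at most $m-k-a(v)$ colors are used in $K$. In the second case, $v$ has exactly $m-k-a(v)+a_k(v)$ colored neighbors in $K$. Both give~\eqref{eq:free}.

When $v$ reveals its $(j+1)$-th color, none of its first $j$ colors is free. So this reveal ends the stage with conditional probability $|F(v)|/(D(v)-j)$.

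The next lemma shows that the procedure uses almost all samples before it gives up. Put
\[
r_0:=\lceil8\bar a/\xi+\sqrt\ell+m/\ell^4\rceil\le73\xi^2m .
\]

\begin{lemma}\label{lem:exhaust}
The probability that the procedure aborts while fewer than $m-r_0$ vertices have revealed their entire final sample is $O(n^{-2})$.
\end{lemma}
\begin{proof}
Let $\mathcal X$ be the event that every $R\subseteq K$ with $|R|=m-r\ge\xi m$ and $r\ge r_0$ satisfies
\[
\Big|\bigcup_{v\in R}L^*(v)\cap A(v)\Big|>m-r/2 .
\]
Fix such a set $R$. At most $4\bar am/r\le\xi m/2$ vertices have $a(v)>r/4$, so at least $\xi m/2$ vertices of $R$ have $|A(v)|\ge m-r/4$. Expose their final samples one color at a time, for a total of at least $\xi m\ell/4$ steps. Let $y_i$ be the amount by which the union found after $i$ steps falls short of $\lceil m-r/4\rceil$, or $0$ if it does not. Each step decreases $y_i$ with probability at least $y_i/2m$.

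By Lemma~\ref{lem:coupon} with $j=\lceil r/4\rceil$, the set $R$ violates $\mathcal X$ with probability at most $\binom mje^{-j\xi\ell/8}$. Since $r\ge m/\ell^4$, we have $\binom mr\binom mj=e^{O(r\ln\ell)}$. Summing over all $R$ and using $r\ge\sqrt\ell$, we see that $\mathcal X$ fails with probability $e^{-\Omega(\ell^{3/2})}$.

Now fix a stage $k$. Call $R\subseteq K$ \emph{closed} if each of its vertices is $v_k$ or has a single color, and every color of $\bigcup_{v\in R}L^*(v)\cap A(v)$ is shared or is used on $R$. If $|R|=m-r$, there are at most $r/2$ shared colors, so this union has size at most $m-r/2$. Thus, on $\mathcal X$, every closed set is either \emph{small}, with fewer than $\xi m$ vertices, or has more than $m-r_0$ vertices.

If the procedure aborts in stage $k$, the set $R$ of reachable vertices has revealed all its samples. It is also closed, because an unused color of $A(v)$ is always free. So it remains to bound the probability that $\mathcal X$ holds and $R$ is small.

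Let $R_0$ be the union of all small closed sets that avoid $v_k$. On $\mathcal X$, the union of two small closed sets is closed and has fewer than $2\xi m$ vertices, so it is again small. Hence $|R_0|<\xi m$. If $R$ is small, then $R\setminus\{v_k\}$ is closed, as $v_k$ has no color, and so it lies in $R_0$. Therefore
\[
L^*(v_k)\subseteq\sigma(R_0)\cup\{\text{shared colors}\}\cup(S(v_k)\setminus A(v_k)).
\]
The right-hand side has at most $\xi m+3\xi m+6\xi m$ colors when $|R_0|<\xi m$. Both it and $R_0$ are determined by the samples of $v_{k+1},\dots,v_m$, since no other vertex is reachable before stage $k$. So the inclusion holds together with $|R_0|<\xi m$ with probability at most $(11\xi)^{\ell/2}=O(n^{-4})$. Sum over $k$.
\end{proof}

\subsubsection*{Loose Almost-Cliques}

\begin{lemma}\label{lem:loose}
Suppose at least $\xi m/200$ vertices of $K$ have $b(v)\ge g:=g(m)$. Then, for a suitable order, the procedure aborts with probability $O(n^{-2})$.
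\end{lemma}
\begin{proof}
In a uniformly random order, a given $v$ has $a_k(v)>(k+g)/2$ for some $k$ with probability at most $\sum_{k>g}2^k(3\xi)^{k/2}=o(1)$. So we can fix an order in which at least $\xi m/300$ vertices have $b(v)\ge g$ and $a_k(v)\le(k+g)/2$ for all $k$. Call these vertices \emph{helpful}. By~\eqref{eq:free}, a reveal by a helpful vertex in stage $k$ ends the stage with probability at least $(k+g)/4m$.

Let $y_i$ be the value of $k+g$ just before the $(i+1)$-th reveal by a helpful vertex, or $0$ if there is no such reveal. If $m-r_0$ vertices reveal their entire sample, then at least $\xi m/500$ of them are helpful. Then $y_N\ge g$ for some fixed $N=\Omega(m\ell)$. By Lemma~\ref{lem:coupon}, this has probability at most
\[
\binom{m+g}ge^{-gN/4m}\le\exp\big(2g\sqrt\ell-\Omega(g\ell)\big)=n^{-\omega(1)} .
\]
Lemma~\ref{lem:exhaust} completes the proof.
\end{proof}

\subsubsection*{Tight Almost-Cliques}

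\begin{lemma}\label{lem:tight}
If $K$ is tight then, for a suitable order and whatever the coloring outside $K$, the procedure succeeds with probability at least $\exp(-(1+o(1))me^{-\ell})$. The error term is uniform in $K$.
\end{lemma}
\begin{proof}
Here $K$ is an entire almost-clique and the final samples have length $\ell$. Let $o_v:=|N_G(v)\setminus K|$, so that $D(v)\le m+o_v$. The average of $a(v)+o_v$ is $\beta(K)\le\ell^{0.9}+m/\ell^4$. Order $K$ so that $a(v_1)\le\dots\le a(v_m)$.

Suppose the $i$-th reveal is made in stage $k=k_i$ by a vertex $v$ that has revealed $j=j_i$ colors before. Let $q_i$ be the conditional probability that it ends the stage. By~\eqref{eq:free} and the inequality $1/x\ge(2m-x)/m^2$ for $x>0$,
\begin{equation}\label{eq:rate}
\frac{q_i}{k_i}\ge\frac{1-a_k(v)/k}{m+o_v-j}\ge\frac1m\Big(1+\frac{j_i}m-d_i\Big),\qquad\text{where}\quad d_i:=\frac{o_v}m+\frac{2a_k(v)}k .
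\end{equation}
A vertex $v_t$ is counted in $a_k(v)$ only if $k>t$ and $v$ is one of its non-neighbors, and these non-neighbors make at most $\ell a(v_t)$ reveals in total. As $a(v_t)$ is non-decreasing and $1/t$ is decreasing, Chebyshev's sum inequality gives $\sum_ta(v_t)/t\le\bar a(1+\ln m)$. Hence, in every run,
\begin{equation}\label{eq:defect}
\sum_id_i\le\ell\beta(K)+2\ell\sum_t\frac{a(v_t)}t\le5\ell\beta(K)\ln m .
\end{equation}

By Lemma~\ref{lem:exhaust}, up to an error of $O(n^{-2})=o(me^{-\ell})$, we only need to bound the probability of the event $\mathcal A$ that the procedure aborts after at least $m-r_0$ vertices have revealed all $\ell$ colors. Note that $r_0=O(\ell^{0.9}+m/\ell^4)$. Fix a small constant $\gamma>0$.

\smallskip\noindent\textbf{Case 1: $m<\gamma n$.} On $\mathcal A$, inequalities~\eqref{eq:rate} and~\eqref{eq:defect} give
\begin{align*}
\sum_i\frac{q_i}{k_i}&\ge\frac{m-r_0}m\Big(\ell+\frac{\ell(\ell-1)}{2m}\Big)-\frac{5\ell\beta(K)\ln m}m\\
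&\ge\ell+\frac{\ell^2}{3m}-O\Big(\frac{\ell^{1.9}\ln m}m+\frac{\ln m}{\ell^3}\Big)\ \ge\ \ell-o(1).
\end{align*}
For the last step, $\ln m=O(\ell)$, and $\ell^{1.9}(\ln m)/m$ is $o(\ell^2/m)$ if $m\le\ell^3$ and $o(1)$ otherwise.

Consider the number of uncolored vertices multiplied by $\exp(\sum q_i/k_i)$, where the sum is over the reveals made so far. This is a supermartingale, because $(k-q)e^{q/k}\le k$. It starts at $m$, and on $\mathcal A$ it ends at a value of at least $e^{\ell-o(1)}$. So $\Pr(\mathcal A)\le(1+o(1))me^{-\ell}$. As $me^{-\ell}=O(\gamma)$, the success probability is at least $\exp(-(1+O(\gamma)+o(1))me^{-\ell})$.

\smallskip\noindent\textbf{Case 2: $m\ge\gamma n$.} Call the $i$-th reveal \emph{clean} if $d_i\le\ell^{-3/2}$. This is known before the reveal is made. By~\eqref{eq:defect}, only $O(m/\sqrt\ell)$ reveals are not clean. So on $\mathcal A$ the procedure makes at least $N$ clean reveals without finishing, for some fixed $N=m(\ell-o(1))$.

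By~\eqref{eq:rate}, a clean reveal in stage $k$ ends the stage with probability at least $(1-\ell^{-3/2})k/m$. Consider a collector who in each step receives at most one coupon, each of $m$ coupons having probability $(1-\ell^{-3/2})/m$. We can couple the two processes so that, after each clean reveal, the number of uncolored vertices is at most the number of missing coupons. After $N$ steps the latter has $j$-th factorial moment
\[
m(m-1)\cdots(m-j+1)\big(1-j(1-\ell^{-3/2})/m\big)^N=(1+o(1))(me^{-\ell})^j .
\]
Here $me^{-\ell}=\Theta_\gamma(1)$, so the number of missing coupons is asymptotically Poisson. Thus $1-\Pr(\mathcal A)\ge\exp(-(1+o(1))me^{-\ell})$.

\smallskip
Since $\gamma$ was arbitrary, the lemma follows.
\end{proof}

\subsection{Concluding the Proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemmas~\ref{lem:step1} and~\ref{lem:step2} and the discussion in Section~\ref{sec:trials}, w.h.p.\ Steps 1 and 2 color all of $W$ from the lists $L$ and leave the tight almost-cliques untouched.

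We then color the loose almost-cliques in turn. By Lemma~\ref{lem:step1}, w.h.p.\ each satisfies the hypothesis of Lemma~\ref{lem:loose} when its turn comes. That hypothesis depends only on the coloring so far, which is independent of the final samples in the almost-clique. So by Lemma~\ref{lem:loose} and a union bound, w.h.p.\ all loose almost-cliques are colored.

Finally, we color the tight almost-cliques in turn, each with its own fresh samples. Their sizes add up to at most $n$. By Lemma~\ref{lem:tight}, they all succeed with conditional probability at least
\[
\prod_{K\text{ tight}}\exp\big(-(1+o(1))|K|e^{-\ell}\big)\ge\exp\big(-(1+o(1))ne^{-\ell}\big)=\exp(-ne^{-\ell})-o(1).\qedhere
\]
\end{proof}

\section{Streaming Algorithms from Palette Sparsification}\label{sec:stream}

We apply the reduction of~\cite{ACK,AA}. The lists can be sampled in advance, the edges then arrive one at a time, and computation after the stream is unrestricted.

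\begin{corollary}
There are single-pass algorithms that find, with probability $1-O(1/n)$,
\begin{itemize}
\item a $(\deg+1)$ list-coloring, storing $O(n\log^2n)$ edges and colors in expectation;
\item a $(1+\eps)\deg$ list-coloring, storing $O_\eps(n\log n)$ edges and colors in expectation.
\end{itemize}
\end{corollary}
\begin{proof}
Sample the lists $L$, with $\ell=\lceil2\ln n\rceil$ in the first case and $\ell=O_\eps(\sqrt{\log n})$ in the second. Store an edge $uv$ only if $L(u)\cap L(v)\ne\emptyset$. Any $L$-coloring of the stored graph is proper for $G$, and one exists with the stated probability by Corollary~\ref{cor:tail} or Theorem~\ref{thm:eps}. An edge $uv$ is stored with probability at most $\ell^2/|S(v)|$. Since $\deg(v)<|S(v)|$, the expected number of stored edges is at most $n\ell^2$.
\end{proof}

\end{document}
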